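\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\setm}{\setminus}
\newcommand{\subs}{\subset}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\rest}{\upharpoonright}

\title{The number of open sets of a topological space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $o(X)$ denote the number of open subsets of a space $X$. A problem of Hajnal and Juh\'asz from the 1970s asks whether $o(X)^\omega=o(X)$ for every infinite Hausdorff, or at least for every infinite regular, space. We settle both versions.
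\begin{enumerate}
\item It is a theorem of ZFC that $o(X)^\omega=o(X)$ for every infinite regular space $X$. Moreover, $o(X)^{<\kappa}=o(X)$ for every strong limit cardinal $\kappa\le o(X)$.

\smallskip

\item If CH holds and $2^{\omega_1}>\aleph_\omega$, then there is a Hausdorff space $X$ with $o(X)=\aleph_\omega$.
\end{enumerate}
For the intermediate class of Urysohn spaces, we show that the existence of a counterexample is equiconsistent with a specific failure of the singular cardinals hypothesis. Relative to a supercompact cardinal, a Urysohn counterexample may have exactly $\aleph_{\omega_1+\omega}$ open sets, which is the least possible number.
\end{abstract}

\maketitle

\section{Introduction}

Which values can a cardinal invariant take on Hausdorff spaces, and which on regular ones? Juh\'asz, van Mill, Soukup and Szentmikl\'ossy \cite{JMSS} answered both questions for the double density spectrum $dd(X)$, the set of densities of the dense subspaces of $X$. Besides the obvious bounds there is just one restriction: $dd(X)$ is closed under countable suprema. The reason is that in infinitely many disjoint open sets one can make infinitely many independent choices. The same reason lies behind Pierce's theorem \cite{P}, by which the number $ro(X)$ of regular open sets satisfies $ro(X)^\omega=ro(X)$ whenever it is infinite.

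The classical problem of this kind concerns $o(X)$, the number of {\em all} open sets. De Groot asked if $o(X)$ is a power of $2$ for every infinite Hausdorff space. Hajnal and Juh\'asz showed that consistently it is not, and asked whether at least
\begin{equation}\label{eq:main}
o(X)^\omega=o(X)
\end{equation}
must hold; see \cite{HJ2}, \cite{J1} and Chapter 4 of \cite{J}. The difficulty is that $o(X)$, unlike $dd(X)$ and $ro(X)$, is not determined by a dense open subspace.

It is known that \eqref{eq:main} holds for all infinite Hausdorff spaces under GCH, and in ZFC for hereditarily paracompact spaces and topological groups (see \cite{J}), as well as for perfectly normal spaces \cite{vDZ}. Hajnal and Juh\'asz showed that a strongly Hausdorff counterexample, in particular a regular one, would violate the singular cardinals hypothesis (see Proposition \ref{pr:nec}). The closest earlier work is Shelah's \cite{Sh2}. He proved \eqref{eq:main} for compact spaces, together with $o(X)^{<\kappa}=o(X)$ for strong limit $\kappa\le o(X)$. He also showed that a Hausdorff counterexample with $o(X)\ge 2^{\mathfrak c}$ implies the existence of $0^\sharp$. As far as we know, the problem has remained open both for regular and for Hausdorff spaces.

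In Section 2 we prove \eqref{eq:main} in ZFC for all infinite regular spaces, and we extend Shelah's second restriction to them as well. In Section 3 we show that \eqref{eq:main} may consistently fail for Hausdorff spaces and, given large cardinals, even for totally separated ones.

Let us fix the terminology. Regular spaces are assumed to be Hausdorff, and $o(X)$ and $ro(X)$ are allowed to be finite. A Hausdorff space is {\em strongly Hausdorff} if every infinite set in it has an infinite subset whose points have pairwise disjoint neighborhoods. Urysohn spaces are strongly Hausdorff \cite{HJ1}. They include the regular spaces and the {\em totally separated} ones, in which any two points are separated by a clopen set.

A cardinal $\rho$ is {\em attained} in $X$ if $X$ has a discrete subspace of size $\rho$. The spread $s(X)$ is the supremum of the attained cardinals. The size of a cellular family (a disjoint family of non-empty open sets) of any subspace of $X$ is attained. We shall use two known results on the spread, the second one only in Theorem \ref{tm:sl}.
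\begin{enumerate}[(A)]
\item (Hajnal and Juh\'asz \cite{HJ1}) If $X$ is strongly Hausdorff and $\cf s(X)=\omega$, then $s(X)$ is attained.
\item (Shelah \cite{Sh2}) If $X$ is Hausdorff and $s(X)>2^{2^{\cf s(X)}}$, then $s(X)$ is attained.
\end{enumerate}

The next two propositions contain the standard facts that we need from topology and from cardinal arithmetic.

\begin{proposition}\label{pr:top}
\begin{enumerate}[(a)]
\item If $Y\subs X$ then $o(Y)\le o(X)$. If $Y$ is dense then $ro(Y)=ro(X)$, and if $Y$ is open then $ro(Y)\le ro(X)$.
\item If $X=\bigcup_i Y_i$ then $o(X)\le\prod_i o(Y_i)$ and $ro(X)\le\prod_i ro(Y_i)$, with equality if the $Y_i$ are open and disjoint.
\item If $X$ is regular, $\mu$ is infinite and $2^\rho\le\mu$ for all attained $\rho$, then every open cover of $X$ has a subcover of size at most $\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is well known. For (b), an open set $G$ is determined by the sets $G\cap Y_i$, and $\overline G$ is determined by their closures in the spaces $Y_i$. If (c) fails then $X$ has a right separated subspace $Y$ of type $\mu^+$. The set $D$ of isolated points of $Y$ is dense in $Y$, so $\mu^+\le w(Y)\le ro(Y)=2^{|D|}\le\mu$, which is absurd.
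\end{proof}

\begin{proposition}\label{pr:ar}
Let $\mu$ be an infinite cardinal.
\begin{enumerate}[(a)]
\item Suppose that $2^\rho\le\mu<\mu^\rho$, and let $\chi=\chi(\mu,\rho)$ be the least cardinal with $\chi^\rho>\mu$. Then $\xi^\rho<\chi$ for all $\xi<\chi$, and
$$\cf\chi\le\rho<\chi\le\mu,\qquad \mu^\rho=\chi^\rho=\chi^{\cf\chi}.$$
Moreover, $\chi^\rho$ is a product of $\rho$ factors taken from any prescribed cofinal set of cardinals below $\chi$.
\item (Hajnal, Shelah) The set $\{\mu^\rho:2^\rho\le\mu\}$ is finite.
\item For any non-zero cardinals $\nu_i$ $(i\in J)$, the set $J$ can be partitioned into finitely many sets $K$ satisfying $\prod_{i\in K}\nu_i=(\sup_{i\in K}\nu_i)^{|K|}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Clearly $\rho$ is infinite, $2<\chi\le\mu$ and $\chi^\rho=\mu^\rho$. If $\xi<\chi\le\xi^\rho$ then $\xi^\rho\ge\chi^\rho>\mu$, against the minimality of $\chi$. In particular $2^\rho<\chi$. Now $\cf\chi>\rho$ would give $\chi^\rho=\chi\le\mu$. So $\chi$ is singular. If the non-zero cardinals $\chi_j<\chi$ $(j<\cf\chi)$ are cofinal in $\chi$, then $\chi^\rho\le\prod_j\chi_j^\rho\le\chi^{\cf\chi}\le\chi^\rho$, which gives the rest.

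(b) The cardinal $\chi(\mu,\rho)$ is a non-increasing function of $\rho$, so it takes finitely many values. By (a) it determines $\mu^\rho$ whenever $\mu^\rho>\mu$.

(c) We may assume that $J$ is an ordinal and the $\nu_i$ are non-decreasing, and we use induction on $J$. Let $K$ be a non-empty final segment of $J$ of least cardinality. If $K$ is not a singleton, then all its non-empty final segments have the same infinite size, so $K$ splits into $|K|$ cofinal subsets. The product over each of these is at least $\sup_{i\in K}\nu_i$. In both cases $K$ is as required, and the induction hypothesis applies to $J\setm K$.
\end{proof}

\section{Counting the open sets of regular spaces}

Suppose that every point of $X$ has a neighborhood with few open sets. How many open sets can $X$ have? As we shall see, the problem of Hajnal and Juh\'asz reduces to this question. We answer it by counting the closed sets, after cutting each of them into finitely many pieces of the following kind.

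\begin{definition}
For an infinite cardinal $\nu$, let $e(\nu)$ be the least $\rho$ with $\nu^\rho>\nu$. A space $E$ is {\em $\nu$-tame} if $ro(E)\le\nu$ and every cellular family of $E$ has size less than $e(\nu)$.
\end{definition}

Note that $e(\nu)\le\nu$ is an infinite regular cardinal and $\nu^{<e(\nu)}=\nu$. Together with Proposition \ref{pr:top}, this gives the following.
\begin{enumerate}[(T1)]
\item Open subspaces of a $\nu$-tame space are $\nu$-tame.
\item In any space, the closure of the union of fewer than $e(\nu)$ many $\nu$-tame subspaces is $\nu$-tame.
\end{enumerate}

The next lemma is in the spirit of the decomposition of complete Boolean algebras in \cite{P}.

\begin{lemma}\label{lm:dec}
Every space $E$ is the union of finitely many closed subspaces, each of which is $\nu$-tame for some infinite $\nu\le ro(E)+\omega$.
\end{lemma}

\begin{proof}
We use induction on $\nu=ro(E)$. If $\nu$ is finite then $E$ is $\omega$-tame. So let $\nu$ be infinite and put $\rho=e(\nu)$. Take a maximal cellular family $\{P_i:i\in J\}$ of sets satisfying $ro(P_i)^\rho\le\nu$, and let $H=E\setm\overline{\bigcup_i P_i}$.

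Suppose that $H$ has a cellular family of size $\rho$, and let $\xi$ be the least value of $ro$ on its members. Then $\xi^\rho\le ro(E)=\nu$, contradicting maximality. Hence $\overline H$ is $\nu$-tame.

Now apply Proposition \ref{pr:ar}(c) to the cardinals $\nu_i=ro(P_i)$. For each piece $K$ of the partition put $E_K=\overline{\bigcup_{i\in K}P_i}$, so that
$$ro(E_K)=\prod_{i\in K}\nu_i=(\sup_{i\in K}\nu_i)^{|K|}\le\nu .$$
If equality held here, we would have $\nu^{|K|}=\nu$, and therefore
$$\nu^\rho=\prod_{i\in K}\nu_i^\rho\le\nu^{|K|}=\nu,$$
which is false. So the induction hypothesis applies to each $E_K$. These finitely many sets and $\overline H$ cover $E$.
\end{proof}

\begin{definition}
An infinite cardinal $\mu$ is a {\em gap cardinal} for $X$ if, for every $\rho$ attained in $X$, we have $2^\rho\le\mu$ and either $\mu^\rho\le\mu$ or $\mu^\rho>o(X)$.
\end{definition}

A gap cardinal for $X$ is also one for every subspace of $X$. Gap cardinals are easy to find.

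\begin{lemma}\label{lm:gap}
Suppose that $\omega\le\mu\le o(X)$ and that $2^\rho\le\mu$ for all attained $\rho$. Then there is an attained $\sigma\ge1$ such that $\mu^\sigma\le o(X)$ and $\mu^\sigma$ is a gap cardinal for $X$.
\end{lemma}

\begin{proof}
By Proposition \ref{pr:ar}(b), we may choose an attained $\sigma\ge1$ for which $\mu^\sigma$ is largest subject to $\mu^\sigma\le o(X)$. It works because $(\mu^\sigma)^\rho=\max\{\mu^\sigma,\mu^\rho\}$ for $\rho\ge1$.
\end{proof}

The following theorem is the heart of the paper.

\begin{theorem}\label{tm:loc}
Let $\mu$ be a gap cardinal for the regular space $X$. If every point of $X$ has a neighborhood $V$ with $o(V)\le\mu$, then $o(X)\le\mu$.
\end{theorem}

\begin{proof}
Call a subspace $Z$ of $X$ {\em small} if $o(Z)\le\mu$.

\medskip
\noindent{\bf Claim 1.} {\em If a subspace $N$ is a topological sum of small sets, then $N$ is small.}
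\medskip

By Proposition \ref{pr:ar}(c), $o(N)$ is a finite product of powers $\xi^\rho\le o(X)$, where $\xi\le\mu$ and $\rho$ is attained. If one of these exceeded $\mu$, we would have $\mu<\xi^\rho=\mu^\rho\le o(X)$. This is impossible for a gap cardinal, so the claim holds.

\medskip

In any subspace $E$, the union $N$ of a maximal cellular family of small sets is dense. Hence $ro(E)=ro(N)\le\mu$. By Lemma \ref{lm:dec}, every closed subset of $X$ is then a finite union of closed sets, each $\nu$-tame for some infinite $\nu\le\mu$. So it suffices to fix an infinite $\nu\le\mu$ and show that $X$ has at most $\mu$ closed $\nu$-tame subsets.

For $Z\subs X$, let $\mathcal T(Z)$ be the family of all $\nu$-tame relatively closed subsets of $Z$, and let $f(Z)=|\mathcal T(Z)|$. By (T1),
\begin{equation}\label{eq:f}
f(Z)\le\prod_i f(Z\cap V_i)\quad\text{whenever the open sets $V_i$ cover $Z$.}
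\end{equation}

\medskip
\noindent{\bf Claim 2.} {\em If $F\subs X$ is $\nu$-tame, then $f(F)\le\mu$.}
\medskip

Since $F$ is regular, its small regular open subsets form a base $\mathcal B$ of $F$, and $|\mathcal B|\le\nu$. For $\mathcal A\subs\mathcal B$, let $N(\mathcal A)$ be the set of points that belong to exactly one member of $\mathcal A$. This set is small by Claim 1.

Given $E\in\mathcal T(F)$, take a maximal $\mathcal A\subs\mathcal B$ whose members have non-empty and pairwise disjoint traces on $E$. Then $|\mathcal A|<e(\nu)$, and $E\cap N(\mathcal A)=E\cap\bigcup\mathcal A$ is dense in $E$. So $E$ is the closure in $F$ of a relatively closed subset of $N(\mathcal A)$. It follows that $f(F)\le\nu^{<e(\nu)}\cdot\mu=\mu$, as claimed.

\medskip

Assume now, towards a contradiction, that $f(X)>\mu$. By Proposition \ref{pr:top}(c), $X$ is covered by small open sets $V_\zeta$ $(\zeta<\mu)$. Let $\delta\le\mu$ be least such that $U=\bigcup_{\zeta<\delta}V_\zeta$ satisfies $f(U)>\mu$. By \eqref{eq:f}, $\delta$ is a limit ordinal. With $\theta=\cf\delta$, we may thus write $U$ as an increasing union of open sets $U_\alpha$ $(\alpha<\theta)$ such that $f(U_\alpha)\le\mu$. In the rest of the proof, bars denote closures in $U$.

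At most $\theta\cdot\mu=\mu$ members $E$ of $\mathcal T(U)$ satisfy $E=\overline{E\cap U_\alpha}$ for some $\alpha$. Take an $E\in\mathcal T(U)$ that does not. For every $\alpha<\theta$ there is then a $\beta<\theta$ with $(E\cap U_\beta)\setm\overline{E\cap U_\alpha}\ne\emptyset$. As $\theta$ is regular, $E$ has a cellular family of size $\theta$. Consequently $\theta$ is attained, and $\theta<e(\nu)$.

By \eqref{eq:f} we have $2^\theta\le\mu<f(U)\le\mu^\theta$. So $\chi=\chi(\mu,\theta)$ is defined and, as $\mu$ is a gap cardinal, $\chi^\theta=\mu^\theta>o(X)$. Fix non-zero cardinals $\chi_i<\chi$ $(i<\theta)$ with
\begin{equation}\label{eq:big}
\prod_{i<\theta}\chi_i=\chi^\theta>o(X).
\end{equation}

\medskip
\noindent{\bf Claim 3.} {\em Let $F\in\mathcal T(U)$ and $\alpha,i<\theta$. There are $\beta\in(\alpha,\theta)$ and $\chi_i$ many sets $F'\in\mathcal T(U)$ with pairwise distinct traces on $U_\beta$, each of which satisfies $F\subs F'$ and $F'\cap U_\alpha=F\cap U_\alpha$.}
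\medskip

Put $Z=U\setm(F\cup U_\alpha)$. For $E\in\mathcal T(U)$ consider the sets
$$E_0=E\cap U_\alpha,\qquad E_1=E\setm(\overline{E_0}\cup F),\qquad E_2=E\setm(\overline{E_0}\cup\overline{E_1}).$$
They are open in $E$, hence $\nu$-tame, and their union is dense in $E$. They lie in $U_\alpha$, $Z$ and $F$ respectively, and their closures in these three subspaces determine $E$. Therefore
$$\mu<f(U)\le f(U_\alpha)\cdot f(Z)\cdot f(F),$$
and Claim 2 gives $f(Z)>\mu$. Since $\chi_i^\theta\le\mu$, by \eqref{eq:f} there is a $\beta\in(\alpha,\theta)$ with $f(Z\cap U_\beta)>\chi_i$.

For $C\in\mathcal T(Z\cap U_\beta)$ let $F'=F\cup\overline C\in\mathcal T(U)$. The open set $U_\alpha$ misses $C$, so $F'\cap U_\alpha=F\cap U_\alpha$. Also $F'\cap Z\cap U_\beta=C$, so different sets $C$ give different traces on $U_\beta$. This proves Claim 3.

\medskip

By recursion on $i\le\theta$ we now define $F_s\in\mathcal T(U)$ for $s\in\prod_{j<i}\chi_j$, and also $\alpha_s<\theta$ when $i<\theta$. Both will be non-decreasing along branches, and we shall have
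\begin{equation}\label{eq:coh}
F_t\cap U_{\alpha_s}=F_s\cap U_{\alpha_s}\quad\text{whenever } s\subsetneq t.
\end{equation}
Start with $F_\emptyset=\emptyset$ and $\alpha_\emptyset=0$. If $s$ has length $i<\theta$, apply Claim 3 to $F_s$, $\alpha_s$ and $i$. Assign the resulting sets $F'$ bijectively to the immediate successors $t$ of $s$, and put $\alpha_t=\beta$ for all of them.

If $t$ has limit length, let $F_t=\overline{\bigcup_{s\subsetneq t}F_s}$ and, if the length is less than $\theta$, let $\alpha_t=\sup_{s\subsetneq t}\alpha_s$. Then $F_t$ is $\nu$-tame by (T2), because $\theta<e(\nu)$. The trace of the union on the open set $U_{\alpha_s}$ is $F_s\cap U_{\alpha_s}$, which is relatively closed, so \eqref{eq:coh} is preserved.

By \eqref{eq:coh} and the successor step, the closed subsets $F_g$ of $U$, for $g\in\prod_{i<\theta}\chi_i$, are pairwise distinct. This contradicts \eqref{eq:big}.
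\end{proof}

Together with Lemma \ref{lm:gap}, this answers the question with which we began the section.

\begin{corollary}\label{co:loc}
Let $X$ be regular and $\mu$ be infinite. Suppose that $2^\rho\le\mu$ for all attained $\rho$, and that every point has a neighborhood $V$ with $o(V)\le\mu$. Then either $o(X)\le\mu$, or $o(X)=\mu^\sigma$ for some infinite attained $\sigma$.
\end{corollary}

The reduction to the local question goes back to Hajnal and Juh\'asz. We include its proof.

\begin{lemma}\label{lm:red}
Let $X$ be an infinite strongly Hausdorff space with $\lambda=o(X)<\lambda^\omega$. Then there are a subspace $Y$ with $o(Y)=\lambda$ and an infinite cardinal $\mu=\mu^\omega$ with $\mu^{+\omega}\le\lambda$ such that $2^\rho\le\mu$ for all attained $\rho$, and every point of $Y$ has a neighborhood $V$ with $o(V)\le\mu$.
\end{lemma}

\begin{proof}
As $\omega$ is attained, we have $2^\omega\le\lambda$. Let $\kappa=\chi(\lambda,\omega)$, and let the infinite cardinals $\kappa_n<\kappa$ increase to $\kappa$. Then $\prod_{n\in a}\kappa_n=\kappa^\omega>\lambda$ for every infinite $a\subs\omega$.

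If $\rho$ is infinite and attained, then $(2^\rho)^\omega=2^\rho\le\lambda$, so $2^\rho<\kappa$. If these powers were unbounded in $\kappa$, then $s(X)$ would have countable cofinality and would not be attained, contrary to (A). So they are bounded by some infinite $\mu<\kappa$.

By increasing $\mu<\kappa$, we may arrange that all but finitely many points have a neighborhood $V$ with $o(V)\le\mu$. Otherwise there are distinct points $x_n$ such that $o(V)>\kappa_n$ for every neighborhood $V$ of $x_n$. Infinitely many of them have pairwise disjoint open neighborhoods, which gives $o(X)\ge\kappa^\omega>\lambda$.

Let $Y$ be $X$ without the finitely many exceptional points, and replace $\mu$ by $\mu^\omega<\kappa$. As $\kappa\le\lambda$ is a limit cardinal, we have $\mu^{+\omega}\le\lambda$.
\end{proof}

\begin{theorem}\label{tm:main}
Every infinite regular space $X$ satisfies $o(X)^\omega=o(X)$.
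\end{theorem}

\begin{proof}
Otherwise take $\lambda$, $Y$ and $\mu$ as in Lemma \ref{lm:red}. By Corollary \ref{co:loc}, $\lambda=o(Y)=\mu^\sigma$ for an infinite $\sigma$. But then $\lambda^\omega=\lambda$.
\end{proof}

Theorem \ref{tm:loc} applies to uncountable exponents too. There may be no uncountable cellular family in $X$, so we use the Erd\H os--Rado theorem to find a suitable one in a subspace.

\begin{theorem}\label{tm:sl}
If $X$ is regular, $\theta$ is infinite and $\beth_\omega(\theta)\le o(X)$, then $o(X)^\theta=o(X)$. Hence $o(X)^{<\kappa}=o(X)$ for every strong limit cardinal $\kappa\le o(X)$.
\end{theorem}

\begin{proof}
Write $\lambda=o(X)$ and $\theta_n=\beth_n(\theta)$, and suppose that $\lambda^\theta>\lambda$. The sequence $\chi(\lambda,\theta_n)$ is non-increasing. Replacing $\theta$ by some $\theta_n$, we may assume that it has a constant value $\chi$. Put $\delta=\theta_2^+$ and $\rho=2^\delta\le\theta_4$. Then $\cf\chi\le\theta$, and $\xi^\rho<\chi$ for all $\xi<\chi$.

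If $\sigma$ is attained then $(2^\sigma)^\theta\le\lambda$, so $2^\sigma<\chi$. These powers are bounded in $\chi$. Indeed, otherwise $s(X)$ is not attained, has cofinality at most $\theta$ and exceeds $\theta_2$, contrary to (B). So Lemma \ref{lm:gap} applies to $\xi^\rho$ for all large $\xi<\chi$. It gives a gap cardinal $\mu\ge\xi$ with $\mu^\rho=\mu\le\lambda$, and hence with $\mu<\chi$. We may therefore choose gap cardinals $\mu_i=\mu_i^\rho<\chi$ for $i<\theta$ such that $\prod_{i<\theta}\mu_i=\chi^\theta>\lambda$.

Fix $i<\theta$ for the moment. The family $\mathcal J_i=\{Z\subs X:o(Z)\le\mu_i\}$ is a proper ideal, closed under unions of $\rho$ sets. If $Y\notin\mathcal J_i$ then, by Theorem \ref{tm:loc}, at least two points of $Y$ have no relative neighborhood in $\mathcal J_i$. Hence there are open sets $V_0(Y)$, $V_1(Y)$ with disjoint closures such that $Y\cap V_k(Y)\notin\mathcal J_i$ for $k<2$.

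Define $Y_s$ for binary sequences $s$ of length at most $\delta$ as follows. Let $Y_\emptyset=X$ and take intersections at limits. Let $Y_{s^\frown k}=Y_s\setm\overline{V_k(Y_s)}$ if $Y_s\notin\mathcal J_i$, and $Y_{s^\frown k}=Y_s$ otherwise. The $\rho$ sets $Y_g$ with $g$ of length $\delta$ cover $X$, so $Y_g\notin\mathcal J_i$ for one such $g$. For $\alpha<\delta$ put $V^i_\alpha=V_{g(\alpha)}(Y_{g\rest\alpha})$ and $Z^i_\alpha=Y_{g\rest\alpha}\cap V^i_\alpha$. Then
$$Z^i_\alpha\notin\mathcal J_i,\qquad Z^i_\alpha\subs V^i_\alpha,\qquad Z^i_\beta\cap\overline{V^i_\alpha}=\emptyset\quad\text{for }\alpha<\beta<\delta .$$

Having done this for all $i$, we use $\rho=2^\delta$ to shrink each $Z^i_\alpha$, keeping it outside $\mathcal J_i$, so that it is either contained in or disjoint from each $V^j_\beta$. Color the pair $\alpha<\beta$ by the two sets
$$\{(i,j):Z^i_\alpha\subs V^j_\beta\}\quad\text{and}\quad\{(i,j):Z^i_\beta\subs V^j_\alpha\}.$$
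There are $2^\theta$ colors. By the Erd\H os--Rado theorem, some homogeneous set contains ordinals $\alpha_i<\beta_i$ $(i<\theta)$ with $\beta_i<\alpha_j$ for $i<j$.

The open set $W_i=V^i_{\beta_i}\setm\overline{V^i_{\alpha_i}}$ includes $Z^i_{\beta_i}$. For $j\ne i$, homogeneity shows that $Z^j_{\beta_j}\subs V^i_{\beta_i}$ iff $Z^j_{\beta_j}\subs V^i_{\alpha_i}$, so $Z^j_{\beta_j}$ misses $W_i$. Thus the union of the sets $Z^i_{\beta_i}$ is their topological sum. It has at least $\prod_i\mu_i>\lambda$ open sets, a contradiction.
\end{proof}

\section{On the number of open sets of non-regular spaces}

In this section we show that regularity cannot be dropped from Theorem \ref{tm:main}. In both of our examples we start with a space of small weight and make the members of almost disjoint families relatively closed. Recall that if $2^\theta=\theta^+$, then a set of size $\theta^+$ has $2^{\theta^+}$ subsets of size $\theta^+$ whose pairwise intersections have size at most $\theta$: take the branches of the binary tree of height $\theta^+$. The following lemma bounds the effect of such a refinement.

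\begin{lemma}\label{lm:ad}
Let $\theta$ be infinite and $|Y|\le2^\theta$. Let $\mathcal A$ be a family of subsets of $Y$ whose pairwise intersections have size at most $\theta$. If the topology of $Y$ is generated by at most $\theta$ sets together with the complements of the members of $\mathcal A$, then $o(Y)\le(|\mathcal A|+2)^\theta$.
\end{lemma}

\begin{proof}
There is a family $\mathcal B$ of size at most $\theta$ such that every open set has the form $\bigcup_{B\in\mathcal B}(B\setm F_B)$, where $F_B$ is either $Y$ or an intersection of sets $\bigcup a_j$ with $a_j\in[\mathcal A]^{<\omega}$. In the latter case $a=\bigcap_j a_j$ is already the intersection of finitely many $a_j$. A point of $F_B\setm\bigcup a$ lies in two distinct sets from these finitely many $a_j$. So $F_B$ is the union of $\bigcup a$ and a set of size at most $\theta$, and there are at most $(|\mathcal A|+2)^\theta$ possibilities for it.
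\end{proof}

The Hausdorff example is the simpler one. The use of a Luzin set in it follows an idea from the work of Roitman \cite{R} and of Kunen and Roitman \cite{KR} on Hausdorff spaces whose spread is not attained.

\begin{theorem}\label{tm:T2}
Assume CH, and let $\lambda=\sup_{n<\omega}\lambda_n$, where $\omega_1\le\lambda_n=\lambda_n^\omega\le2^{\omega_1}$. Then there is a Hausdorff space $X$ of size $\omega_1$ with $o(X)=\lambda$. In particular, if $2^{\omega_1}>\aleph_\omega$ then we may have $o(X)=\aleph_\omega$.
\end{theorem}

\begin{proof}
Let $C=(2^\omega)^\omega$. The usual construction of a Luzin set gives an uncountable $X\subs C$ such that every dense open subset of $C$ contains all but countably many points of $X$. We may also arrange that $x(m)\ne y(m)$ for all distinct $x,y\in X$ and all $m$, because this excludes only a meager set at each step.

Partition $X$ into uncountable sets $X_n$ $(n<\omega)$ and let $U_n=\bigcup_{k\le n}X_k$. Choose a family $\mathcal A_n$ of $\lambda_n$ uncountable subsets of $X_n$ with pairwise countable intersections. Our topology on $X$ is generated by the sets
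$$\{x\in U_m:x(m)\in B\}\setm A,$$
where $m<\omega$, $B$ is clopen in $2^\omega$ and $A\in\mathcal A_m\cup\{\emptyset\}$. Any two points lie in some $U_m$ and differ at $m$, so $X$ is Hausdorff.

The members of $\mathcal A_n$ are closed in $X_n$, and so Lemma \ref{lm:ad} gives $o(X_n)=\lambda_n$. Hence $o(X)\ge\lambda$, while $o(U_n)\le\lambda$ for all $n$. As $X$ has only $\omega_1$ countable subsets, it remains to show that an open set $G$ which is contained in no $U_n$ is co-countable.

For each $k$, pick a point of $G\setm U_k$ and a finite intersection of generating sets that contains this point and lies in $G$. All these generating sets have $m>k$. So there is a non-empty clopen set $O_k\subs C$, depending only on coordinates above $k$, such that $O_k\cap U_k\subs G$. For each $n$, the set $\bigcup_{k\ge n}O_k$ is dense and open in $C$, and its trace on $X_n$ lies in $G$. Therefore $X_n\setm G$ is countable for every $n$.
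\end{proof}

As GCH implies \eqref{eq:main} for infinite Hausdorff spaces, the Hausdorff version of the problem is thus independent of ZFC. For strongly Hausdorff spaces, a counterexample requires much more. The following necessary condition is due to Hajnal and Juh\'asz (see \cite{J1} and Chapter 4 of \cite{J}). We give the short proof in the form that we need.

\begin{proposition}\label{pr:nec}
Let $X$ be an infinite strongly Hausdorff space with $\lambda=o(X)<\lambda^\omega$. Then there is a singular cardinal $\chi$ of uncountable cofinality $\theta$ such that $\xi^\theta<\chi$ for all $\xi<\chi$, and $\chi^{+\omega}\le\lambda<\chi^\theta$. In particular, $\lambda\ge\aleph_{\omega_1+\omega}$.
\end{proposition}

\begin{proof}
Take $Y$ and $\mu$ from Lemma \ref{lm:red}. For $y\in Y$ fix an open neighborhood $V_y$ in $Y$ with $|V_y|\le o(V_y)\le\mu$. If $|Y|>\mu^+$, then Hajnal's free set theorem \cite{H} gives a set $D\subs Y$ of size $|Y|$ with $V_y\cap D=\{y\}$ for $y\in D$, which contradicts $2^{|D|}\le\mu$. So, replacing $\mu$ by $\mu^+$, we may assume that $|Y|\le\mu$.

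There are then at most $\mu$ sets that are locally closed in some $V_y$. Every closed subspace of $Y$ has a cellular family of such sets with dense union. By Proposition \ref{pr:ar}(b), it follows that $\lambda\le\mu^\rho$ for some attained $\rho$. Here $\rho$ is infinite, and so $\lambda<\lambda^\omega\le\mu^\rho$. Now $\chi=\chi(\mu,\rho)$ is as required. Its cofinality is uncountable because $\chi^\omega\le\mu^\omega=\mu$.
\end{proof}

We are going to show that, up to forcing, this condition is also sufficient, even for a totally separated counterexample. Like the Hausdorff spaces constructed in \cite{JMSS}, ours will be a subset of a Cantor cube in which additional sets are declared closed. These sets will be indexed by the chains of a tree.

\begin{lemma}\label{lm:space}
Let $\mu$ be singular with $\theta=\cf\mu>\omega$ and $\xi^\theta<\mu$ for all $\xi<\mu$. Suppose that $2^\theta=\theta^+$ and $2^{\theta^+}\ge\mu$. Let $T$ be a tree of height $\theta$, with levels $T_\alpha$ of size less than $\mu$, that has exactly $\lambda\ge\mu$ cofinal branches. Then there is a totally separated space $X$ of size $\theta^+$ with $o(X)=\lambda$.
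\end{lemma}

\begin{proof}
Call $\mathcal E$ a {\em test family} if it consists of $\theta$ finite partial functions from $\theta$ to $2$ with pairwise disjoint domains. List the test families as $\{\mathcal E_\gamma:\gamma<\theta^+\}$, and fix $h:\theta^+\to\theta$ that takes each value $\theta^+$ times. For $\gamma<\theta^+$ choose $x_\gamma\in\{0,1\}^\theta$ that has its first $1$ at $h(\gamma)$ and that, for each $\gamma'<\gamma$, differs from $x_{\gamma'}$ and extends a member of $\mathcal E_{\gamma'}$. These at most $\theta$ requirements can be met one by one, as fewer than $\theta$ values of $x_\gamma$ are fixed at any stage.

Let $X=\{x_\gamma:\gamma<\theta^+\}$, $X_\alpha=\{x_\gamma:h(\gamma)=\alpha\}$ and $U_\alpha=\bigcup_{\beta<\alpha}X_\beta$. We have arranged that
\begin{itemize}
\item[$(*)$] for every test family $\mathcal E$, all but at most $\theta$ points of $X$ extend a member of $\mathcal E$.
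\end{itemize}

For $t\in T_\alpha$ choose $A_t\subs X_\alpha$ of size $\theta^+$ so that $|A_s\cap A_t|\le\theta$ whenever $s\ne t$. Let $\mathcal C$ be the family of all finite unions of chains of $T$, and put $A(c)=\bigcup_{t\in c}A_t$ for $c\in\mathcal C$. There are fewer than $\mu$ chains below any given level, and every other chain lies in a cofinal branch. Hence $|\mathcal C|\le\lambda$.

Our topology on $X$ has as a base the sets $[\varepsilon]\setm A(c)$, where $c\in\mathcal C$, $\varepsilon$ is a finite partial function from $\theta$ to $2$, and $[\varepsilon]=\{x\in X:\varepsilon\subs x\}$. It refines the product topology, so it is totally separated. Distinct cofinal branches $b$ give distinct closed sets $A(b)$, so $o(X)\ge\lambda$.

Each $c\in\mathcal C$ meets $T_\alpha$ in a finite set. Lemma \ref{lm:ad} therefore gives $o(X_\alpha)\le(|T_\alpha|+2)^\theta<\mu$. It also gives $o(A_t)\le\theta^+$, because the traces on $A_t$ of the other sets $A_s$ have size at most $\theta$, and there are only $\theta^+$ such subsets of $A_t$. By Proposition \ref{pr:top}(b), we get $o(Z)<\mu$ for every set
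\begin{equation}\label{eq:Z}
Z=U_\alpha\cup A(c)\cup N\qquad(\alpha<\theta,\ c\in\mathcal C,\ N\in[X]^{\le\theta}).
\end{equation}
There are at most $\lambda$ such sets. So $o(X)\le\lambda$ will follow if we show that, for any open set $G$ contained in no $U_\alpha$, the complement of $G$ lies in a set of the form \eqref{eq:Z}.

For each $i<\theta$, pick a point of $G\setm U_i$ and a basic neighborhood $[\varepsilon_i]\setm A(c_i)\subs G$ of it with $i\in\dom\varepsilon_i$. Note that $\varepsilon_i$ vanishes below $i$. There are $n<\omega$, $\alpha<\theta$ and a set $I\subs\theta\setm\alpha$ of size $\theta$ such that each $c_i$ $(i\in I)$ is a union of $n$ chains, and the sets $\dom\varepsilon_i$ $(i\in I)$ form a $\Delta$-system with root $r\subs\alpha$. Let $\eta_i$ be the restriction of $\varepsilon_i$ to $\dom\varepsilon_i\setm r$. Any $\theta$ of the functions $\eta_i$ $(i\in I)$ form a test family. Both $\varepsilon_i$ and the points outside $U_\alpha$ vanish on $r$, so for $i\in I$ we have
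\begin{equation}\label{eq:G}
[\eta_i]\setm(U_\alpha\cup A(c_i))\subs G.
\end{equation}

Let $c$ be the set of those $t\in T$ that belong to $c_i$ for all but fewer than $\theta$ many $i\in I$. Every finite subset of $c$ lies in some $c_i$, so the antichains of $c$ have size at most $n$. Take an antichain of $c$ of maximum size. For each of its members, the elements of $c$ comparable with it form a chain, and these chains cover $c$. Thus $c\in\mathcal C$.

The set $R=\bigcup_{i\in I}c_i$ has size at most $\theta$. Let $N$ consist of the points $x\in X$ for which one of the following holds:
\begin{enumerate}[(i)]
\item $x\in A_s\cap A_t$ for some distinct $s,t\in R$;
\item $x$ extends no $\eta_i$ with $i\in I$;
\item for some $t\in R\setm c$, $x$ extends no $\eta_i$ with $i\in I$ and $t\notin c_i$.
\end{enumerate}
By $(*)$ we have $|N|\le\theta$.

Now let $x\in X\setm(U_\alpha\cup A(c)\cup N)$. If $x$ lies in no $A_t$ with $t\in R$, take any $i\in I$ with $\eta_i\subs x$. Otherwise $x\in A_t$ for exactly one $t\in R$, and $t\notin c$. In that case take $i\in I$ with $\eta_i\subs x$ and $t\notin c_i$. Either way $x\notin A(c_i)$, so $x\in G$ by \eqref{eq:G}.
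\end{proof}

Trees with a prescribed number of branches at singular cardinals have been studied by Shelah; see the introduction of \cite{Sh3}. We have to enlarge $2^{\theta^+}$ as well, and one forcing will serve both purposes.

\begin{theorem}\label{tm:Ur}
Let $\mu$ be singular with $\theta=\cf\mu>\omega$ and $\xi^\theta<\mu$ for all $\xi<\mu$, and let $\mu\le\lambda\le\mu^\theta$. Then there is a generic extension, with no new $\theta$-sequences of ordinals and the same cardinals above the original $2^\theta$, in which some totally separated space $X$ satisfies $o(X)=\lambda$.
\end{theorem}

\begin{proof}
Adding a Cohen subset of $\theta^+$ is a forcing of size $2^\theta$ that adds no $\theta$-sequences and makes $2^\theta=\theta^+$. It preserves our assumptions, so we may suppose that $2^\theta=\theta^+$.

Fix increasing cardinals $\mu_\alpha<\mu$ $(\alpha<\theta)$, cofinal in $\mu$, with $\mu_0=\theta^+$. The set $\Pi=\prod_{\alpha<\theta}\mu_\alpha$ has size $\mu^\theta$. For $b\in\Pi$ let $\hat b=\{b\rest\beta:0<\beta<\theta\}$. The levels of the tree $S=\bigcup_{b\in\Pi}\hat b$ have size less than $\mu$. Choose distinct $b_{\xi,i}\in\Pi$ for $\xi<\lambda$ and $i<\theta^+$ with $b_{\xi,i}(0)=i$, and let $B$ be the set of all of them.

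For $D\subs S$, let $D'$ be the set of those $s\in S$ of limit length whose predecessors in $S$ all belong to $D$. If $|D|\le\theta$ then $|D'|\le\theta^+$.

A condition of our forcing $\mathbb P$ is a function $p$ into $2$ such that
\begin{enumerate}[(a)]
\item $\dom p$ is a downward closed subset of $S$ of size at most $\theta$;
\item if $b\in\Pi$ and $\hat b\subs p^{-1}(1)$, then $b\in B$.
\end{enumerate}
We put $q\le p$ if $q\supset p$ and $q(s)=0$ for all $s\in\dom q$ that lie in $(\dom p)'\setm\dom p$. This is a partial order.

We first show that $\mathbb P$ adds no $\theta$-sequences. Let $\gamma\le\theta$ be a limit ordinal, and let $\langle p_j:j<\gamma\rangle$ be a decreasing sequence with $p_j=\bigcup_{k<j}p_k$ for limit $j$. It suffices to check that $p=\bigcup_{j<\gamma}p_j$ satisfies (b). Indeed, $p$ is then a lower bound of the sequence, and so we can meet $\theta$ dense sets in turn.

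Suppose that $\hat b\subs p^{-1}(1)$. We need a $j$ with $\hat b\subs\dom p_j$. If $\gamma<\theta$, it exists by (a) and the regularity of $\theta$. If $\gamma=\theta$ and there is no such $j$, then there is a limit ordinal $\delta<\theta$ such that $\{b\rest\beta:0<\beta<\delta\}$ is included in $\dom p_\delta$, but not in $\dom p_j$ for any $j<\delta$. Then $b\rest\delta\in(\dom p_\delta)'\setm\dom p_\delta$. Hence $p(b\rest\delta)=0$, a contradiction.

Next, $\mathbb P$ has the $\theta^{++}$-chain condition. Given $\theta^{++}$ conditions, by $2^\theta=\theta^+$ we may assume that their domains form a $\Delta$-system with root $r$ and that they agree on $r$. At most $\theta^+$ of the domains meet $r'\setm r$. Let $p,q$ be two of the remaining conditions. Then $p\cup q$ is a condition, since a branch covered by the two domains lies in one of them. Any $s\in\dom q$ in $(\dom p)'\setm\dom p$ would belong to $r'\setm r$. So $p\cup q\le p$, and symmetrically $p\cup q\le q$.

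Thus $\mathbb P$ preserves all cardinals, the equality $2^\theta=\theta^+$ and our assumptions on $\mu$. Any condition can be strengthened by extending it with zeros to a larger domain satisfying (a). So the union $g$ of the generic filter is defined on all of $S$. Let $T$ consist of those $s\in S$ for which $g$ is $1$ at $s$ and at all predecessors of $s$.

Every cofinal branch of $T$ is $\hat b$ for some $b$ in the ground model. By density, $\hat b$ lies in the domain of a condition in the generic filter, so $b\in B$. Hence $T$ has at most $\lambda$ cofinal branches.

Finally, let $p\in\mathbb P$ and let $\xi,\eta<\lambda$ be distinct. Choose $i<\theta^+$ with $\langle i\rangle\notin\dom p$. Extending $p$ by $1$ on $\hat b_{\xi,i}$ and by $0$ on $\hat b_{\eta,i}\setm\hat b_{\xi,i}$ gives a stronger condition. By genericity, the sets $\{i<\theta^+:\hat b_{\xi,i}\subs T\}$, for $\xi<\lambda$, are therefore non-empty and pairwise distinct. So $T$ has exactly $\lambda$ cofinal branches and $2^{\theta^+}\ge\lambda$. Lemma \ref{lm:space} now gives the space.
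\end{proof}

Applying this with $\lambda=\mu^{+\omega}$, and using Proposition \ref{pr:nec} for the converse, we obtain the following.

\begin{corollary}
The following statements are equiconsistent over ZFC.
\begin{enumerate}[(i)]
\item Some infinite strongly Hausdorff space $X$ has $o(X)<o(X)^\omega$.

\smallskip

\item Some infinite Urysohn space $X$ has $o(X)<o(X)^\omega$.

\smallskip

\item Some totally separated space $X$ has $\cf o(X)=\omega$.

\smallskip

\item There is a singular cardinal $\mu$ of uncountable cofinality $\theta$ such that $\xi^\theta<\mu$ for all $\xi<\mu$, and $\mu^\theta>\mu^{+\omega}$.
\end{enumerate}
\end{corollary}

The lower bound in Proposition \ref{pr:nec} is also sharp.

\begin{corollary}
If the existence of a supercompact cardinal is consistent, then so is the existence of a totally separated space $X$ with $o(X)=\aleph_{\omega_1+\omega}$.
\end{corollary}

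\begin{proof}
By \cite{Sh1} it is then consistent that $\mu=\aleph_{\omega_1}$ is strong limit and $\mu^{\omega_1}=2^\mu>\aleph_{\omega_1+\omega}$. Apply Theorem \ref{tm:Ur} with $\lambda=\mu^{+\omega}$. As $2^{\omega_1}<\aleph_{\omega_1}$, only countably many cardinals are collapsed, all of them below $\mu$. So $\lambda$ is still $\aleph_{\omega_1+\omega}$ in the extension.
\end{proof}

\end{document}
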